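\documentclass{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[utf8]{inputenc}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cS}{\mathcal S}
\newcommand{\sgn}{\operatorname{sgn}}
\title{Optimal volatility estimation for semimartingales with arbitrary jump activity\\ sampled at hitting times}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
\noindent We estimate the integrated volatility of an It\^o semimartingale which is observed whenever it has moved by at least $\eps$ since the last observation. This produces $n\asymp\eps^{-2}$ observations. With $n$ equidistant observations, jumps of activity $r>1$ are known to limit the rate to $(n\log n)^{(2-r)/2}$, even for L\'evy processes. We prove that at hitting times this obstruction disappears. One estimator converges at rate $\sqrt n$, with the asymptotic variance of the case without jumps, for every L\'evy process with a Brownian component. It also does so for semimartingales of any activity $r<2$ whose characteristics are as regular in time as a Brownian motion. No stable-like behavior of the small jumps is assumed. More generally, for characteristics of regularity $H$, the minimax rate is $\sqrt n$ if $2H>r-1$, and $n^{1-r/2+H}$ up to a logarithmic factor otherwise. The proofs rest on an exact formula for the Gaussian coefficient of a L\'evy process in terms of its exit time and overshoot from a small interval.
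\end{abstract}

\section{Introduction}

\noindent Separating the Brownian part of a process from its jumps is a central problem of high frequency statistics. The usual target is the integrated volatility $C_t$ of an It\^o semimartingale $Y$ observed at $n$ equidistant times. Truncated and multipower variations \cite{mancini,bns} converge at rate $\sqrt n$ when the jumps have activity $r<1$. For $r>1$, Jacod and Rei\ss\ \cite{jr} showed that no estimator improves on the rate $(n\log n)^{(2-r)/2}$, already over L\'evy processes for which $\int(|x|^r\wedge1)\nu(dx)$ is bounded. The rate $\sqrt n$ has been recovered when the small jumps are close to those of stable processes \cite{jt,bfh}. Without such a structure, the exponent of the best rate tends to zero as $r$ approaches $2$.\\

\noindent Transaction data are not equidistant, since observations are often triggered by price moves. Rosenbaum and Tankov \cite{rt} modeled this, in the presence of jumps, by the sampling times
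\begin{equation}\label{scheme}
T_0=0,\qquad T_{i}=\inf\{t>T_{i-1}:|Y_t-Y_{T_{i-1}}|\geq\eps\},
\end{equation}
with $\eps\to0$. For time-changed L\'evy processes, they estimate the time change through the number $N_t$ of sampling times in $(0,t]$. When there is a Brownian component, their central limit theorem requires jumps of finite variation and an independent time change.\\

\noindent Endogenous sampling is by now well understood for continuous processes \cite{fukasawa,fr,lmrzz}, and estimators based on passage times have been designed to resist occasional jumps \cite{ads}. Vetter and Zwingmann \cite{vz} treat the realized variance at exit times from a grid, for finitely many jumps and deterministic characteristics. They point to the exit problem for jump processes as the obstacle to going further. We are not aware of any central limit theorem for the integrated volatility at hitting times which allows for general jumps of infinite variation.\\

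\noindent We show that the scheme \eqref{scheme} is much more informative than equidistant sampling. We construct an estimator $\widehat C^\eps$, which involves no knowledge of the model, such that
$$
\eps^{-1}(\widehat C^\eps_t-C_t)\longrightarrow\sqrt{2/3}\;W'_{C_t}
$$
stably in law, where $W'$ is an independent Brownian motion. Since $\eps^2N_t\to C_t$, this is the parametric rate, and the limit is that of $\eps^2N_t$ for a continuous process. The result holds as soon as $2H>r-1$, where $H$ is the regularity in time of the characteristics. It therefore covers all $r<2$ when the characteristics are themselves It\^o semimartingales, with arbitrary leverage, and it covers every L\'evy process with a Brownian component. We also prove that the rate $\sqrt n$ is out of reach when $2H<r-1$, and we find the minimax exponent in that case.\\

\noindent The reason for the gain is the following. A process with a Brownian component can creep over a barrier, that is, reach it without overshoot \cite{millar}. Jumps of size $\delta\ll\eps$ and intensity $\lambda$ add $\lambda\delta^2$ to the apparent variance, and an increment over a fixed time step hardly distinguishes them from Brownian noise. But they also cause an overshoot with a probability of order $\lambda\delta^2$. The bias due to small jumps is thus visible in the data, however small the jumps are. To reach all values of $r$, it must be removed to all orders and for all jump sizes at once. We do this with an exact equation for the exit problem, from which the L\'evy measure has been eliminated.\\

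\noindent Three ideas are borrowed. We eliminate an unknown convolution factor by comparing two of its outputs, as in blind channel identification \cite{xltk}. We estimate the terms of a power series on disjoint blocks of data, as in \cite{kl}. Our lower bound uses a jump intensity which reacts to the price between observations, as Liu \cite{liu} does for equidistant sampling, together with a matching of marginal laws in the manner of Gy\"ongy \cite{gyongy}.\\

\noindent Section \ref{inversion} gives the inversion formula for L\'evy processes. Section \ref{exit} introduces the semimartingale model and compares its exit laws with those of L\'evy processes. The estimator and its central limit theorem are in Section \ref{secclt}, and the minimax rates in Section \ref{secminimax}. All proofs are collected in Section \ref{proofs}.

\section{Inversion of the exit problem for L\'evy processes}\label{inversion}

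\noindent In this section we recover the Gaussian coefficient of a L\'evy process from the law of its exit from $I=(-1,1)$, when the drift and the jumps are small compared with the Brownian part. This is the situation obtained by rescaling $(-\eps,\eps)$ to $I$.

\paragraph{Preliminaries and notation}
Characteristics refer to the truncation function $x1_{|x|\leq1}$. We put $O=\{|x|>1\}$ and identify integrable functions with measures. For a finite signed measure $\rho$, we write $\rho(f)=\int f\,d\rho$, and $\|\rho\|$ is the total variation. Norms on product spaces are sums of norms.

Let $g(x,x')=(1+x\wedge x')(1-x\vee x')$ on $I^2$, extended by zero, be the Green function of Brownian motion. For $\rho$ carried by $I$, set
\begin{gather*}
\Gamma\rho(x)=\int g(x,x')\rho(dx'),\qquad \langle\rho\rangle=\int\Gamma\rho(x)\,dx=\int(1-x^2)\rho(dx),\\
\cB\rho=\tfrac12(\Gamma\rho)''=\rho\big(\tfrac{1+x}2\big)\delta_1+\rho\big(\tfrac{1-x}2\big)\delta_{-1}-\rho .
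\end{gather*}
We shall use
$$
G_0=\Gamma\delta_0=(1-|x|)_+,\quad D=\cB\delta_0=\tfrac12(\delta_1+\delta_{-1})-\delta_0,\quad V=\cB G_0=\delta_0+D-G_0 .
$$

For a bounded Borel function $f$ on $I\setminus\{0\}$, let $\tilde f=f$ on $I\setminus\{0\}$, and for $1<|x|<2$ let
$$
\tilde f(x)=2f(x-\sgn x)-f(x-2\sgn x),\qquad f^\flat(x)=f(x-\sgn x).
$$
Both functions are zero elsewhere. Given a finite measure $\rho$ on $\mathbb R$ and two numbers $M_0,M_1$, we define a pair $(w,v)=\Lambda(\rho,M_0,M_1)$ of measures on $I\setminus\{0\}$ by
\begin{equation}\label{Lambda}
\begin{aligned}
w(f)&=\rho(\tilde f)+M_0\,(G_0*\tilde f)(0)+M_1\big\{(G_0*\tilde f)(1)-(G_0*\tilde f)(0)\big\},\\
v(f)&=w(f)-2(\rho+G_0*w)(f^\flat).
\end{aligned}
\end{equation}

\paragraph{The exit data}
An exit at time $\tau$ and position $\xi$, read with a unit of time $s>0$, is encoded by
$$
\zeta(\tau,\xi;s)=\Big(1_O(\xi)\delta_\xi,\ \frac\tau s1_O(\xi)\delta_\xi,\ \xi1_{|\xi|=1},\ 1-\frac\tau s\Big).
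$$
This is a vector of the form $z=(m,n,\alpha,\ell)$, where $m,n$ are finite measures on $O$ and $\alpha,\ell$ are real. We write $\|z\|_*=\|m\|+\|n\|+|\alpha|$, so that $\|z\|=\|z\|_*+|\ell|$. For such a $z$, consider the following system, whose unknowns are $w,v$ and a measure $\check n$ on $O$:
\begin{equation}\label{system}
\begin{aligned}
\check n&=n+\langle w\rangle n+\ell\check n,\\
(w,v)&=\Lambda\big(D*\check n-V*m+\cB w*(\check n+v)-\cB(\Gamma w+v)*(m+w),\,-m(O),\,\alpha\big).
\end{aligned}
\end{equation}
Put $Z=(z,w,v,\check n)$ and insert the first equation in the term $D*\check n$. The system becomes $Z=\mathcal Lz+\mathcal Q(Z,Z)$, where, with $Q=\langle w\rangle n'+\ell\check n'$,
\begin{align*}
\mathcal Lz&=\big(z,\ \Lambda(D*n-V*m,-m(O),\alpha),\ n\big),\\
\mathcal Q(Z,Z')&=\big(0,\ \Lambda(D*Q+\cB w*(\check n'+v')-\cB(\Gamma w+v)*(m'+w'),0,0),\ Q\big).
\end{align*}
Define multilinear maps recursively by $Z_1=\mathcal L$ and
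\begin{equation}\label{recursion}
Z_j(z_1,\dots,z_j)=\sum_{i=1}^{j-1}\mathcal Q\big(Z_i(z_1,\dots,z_i),Z_{j-i}(z_{i+1},\dots,z_j)\big).
\end{equation}
Let $\Phi_j=\langle w_j\rangle$, where $w_j$ is the $w$-component of $Z_j$, and let $R=4\|\mathcal L\|\max(1,\|\mathcal Q\|)$. The forms $\Phi_j$ and the number $R\geq 4$ are universal.

\begin{proposition}\label{inv.prop}${}$
\begin{enumerate}
\item Regard real numbers as measures on a point. Then $\Phi_j$ is the integral of a bounded Borel function against the product of its arguments, and
\begin{equation}\label{phibound}
|\Phi_j(z_1,\dots,z_j)|\leq R^j\|z_1\|\cdots\|z_{j-1}\|\,\|z_j\|_* .
\end{equation}
Moreover, $\Phi_1(z)$ depends only on $m$ and $n$.
\item There is a universal $p_0>0$ with the following property. Let $X$ be a L\'evy process with triplet $(A,\nu,\gamma)$ such that $A>0$ and $|\gamma|+\int(y^2\wedge1)\nu(dy)\leq p_0A$. Let $\tau$ be its exit time from $I$, let $s>0$, and put $z=E[\zeta(\tau,X_\tau;s)]$. If $\|z\|\leq1/(4R)$, then
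\begin{equation}\label{formula}
A\,E[\tau]=1+\sum_{j\geq1}\Phi_j(z,\dots,z).
\end{equation}
\end{enumerate}
\end{proposition}

\begin{remark}
The condition on $z$ holds if $p_0$ is small and $s$ is close enough to $E[\tau]$. Within this range the formula is exact, so that a rough value of $s$ creates no bias. The constants do not depend on the jump activity.
\end{remark}

\begin{remark}\label{first.rem}
For $f(x)=1-x^2$ one finds $\tilde f(x)=3-x^2$ when $1<|x|<2$, and
$$
\Phi_1(z)=n(D*\tilde f)-m\big(V*\tilde f+\tfrac56\big).
$$
At first order, an exit by creeping thus counts for $1$, an exit with $|\xi|>3$ counts for $1/6$, and an exit with a tiny overshoot counts for $(1-3\tau/s)/2$.
\end{remark}

\section{The first exit time and the overshoot for semimartingales}\label{exit}

\noindent We now let the characteristics be random and time dependent. We show that the law of one exit is close, in total variation for the overshoot, to that of a L\'evy process.

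\paragraph{Assumptions}
Let $Y$ be an It\^o semimartingale on a space $(\Omega,\cF,(\cF_t),P)$ satisfying the usual conditions, with spot characteristics $(b_t,c_t,F_t)$, and let $C_t=\int_0^tc_u\,du$. For $r\in[1,2]$, $H\in(0,1]$ and $K\geq2$, we write $Y\in\cS(r,H,K)$ if the following conditions hold.
\begin{itemize}
\item[($\mathbf B$)] $|b_t|\leq K$ and $1/K\leq c_t\leq K$.
\item[($\mathbf J$-$r$)] $F_t(dx)=a_t(x)F(dx)$, where $a$ is jointly measurable with values in $[0,1]$ and $F$ is a deterministic measure with $\int(|x|^r\wedge1)F(dx)\leq K$.
\item[($\mathbf R$-$H$)] Each of the processes $U=b$, $U=c$ and $U=a(x)$, $x\in\mathbb R$, is adapted and c\`adl\`ag, and for all finite stopping times $T$ and $h\in(0,1]$,
$$
E\Big[\sup_{u\leq h}|U_{T+u}-U_T|\,\Big|\,\cF_T\Big]\leq Kh^H .
$$
\end{itemize}
Activities below $1$ are included in the case $r=1$. The measure $F$ need not be symmetric, absolutely continuous or regularly varying.

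\paragraph{Freezing the characteristics}
For $\eps<1$, set $\eta=\eps^{2H}$ and
$$
p=K\eps+\int\omega_\eps\,dF,\qquad\omega_\eps(x)=x^2\wedge\eps^2+\eps|x|1_{\eps<|x|\leq1}.
$$
Then $p\leq3K\eps^{2-r}$. By dominated convergence, $p\to0$ also when $r=2$. From now on, $\lesssim$ and $O(\cdot)$ involve constants depending only on $K$, unless stated otherwise.

For a finite stopping time $T$, the process $X_t=\eps^{-1}(Y_{T+\eps^2t}-Y_T)$ has the spot characteristics
\begin{equation}\label{rescaled}
\beta_t=\eps\Big(b_u-\int_{\eps<|x|\leq1}xF_u(dx)\Big),\qquad c_u,\qquad\nu_t(dy)=\eps^2F_u(\eps\,dy),
\end{equation}
where $u=T+\eps^2t$. Let $\tau$ be its exit time from $I$, let $\xi=X_\tau$, and let $\theta=\int_0^\tau c_{T+\eps^2t}\,dt$. For a stopping time $S\leq T$, we denote by $(\tau^\circ,\xi^\circ)$ the exit time and position of the L\'evy process whose characteristics are \eqref{rescaled} with $u=S$, and by $E^\circ$ the expectation for this process. Finally, put
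$$
\Theta(S,T)=\eta+|b_T-b_S|+|c_T-c_S|+p^{-1}\int|a_T-a_S|\,\omega_\eps\,dF .
$$

\begin{proposition}\label{freeze.prop}
Let $Y\in\cS(r,H,K)$, and assume that $p$ is below a constant depending only on $K$. Write $E_T=E[\,\cdot\,|\cF_T]$ and $\Theta=\Theta(S,T)$, and let $q\in\{0,1\}$.
\begin{enumerate}
\item There is a constant $K'$, depending only on $K$, such that $E_T[e^{\tau/K'}]\leq2$. Moreover, $E_T[\Theta(T,T+\eps^2\tau)]\lesssim\eta$.
\item We have $E_T[\tau^q1_O(\xi)]+|E_T[\xi1_{|\xi|=1}]|\lesssim p$, and for $f$ continuous on $[-1,1]$,
$$
E_T\int_0^\tau f(X_t)c_{T+\eps^2t}\,dt=G_0(f)+O(p\|f\|_\infty).
$$
In particular, $E_T[\theta]=1+O(p)$.
\item We have $|E_T[\tau]-E^\circ[\tau^\circ]|\lesssim\Theta$, while
\begin{align*}
\big\|E_T[\tau^q1_O(\xi)\delta_\xi]-E^\circ[(\tau^\circ)^q1_O(\xi^\circ)\delta_{\xi^\circ}]\big\|&\lesssim p\Theta,\\
\big|E_T[\xi1_{|\xi|=1}]-E^\circ[\xi^\circ1_{|\xi^\circ|=1}]\big|+\big|E_T[\theta]-c_SE^\circ[\tau^\circ]\big|&\lesssim p\Theta .
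\end{align*}
\end{enumerate}
Parts 1 and 2 apply in particular to the frozen process.
\end{proposition}

\begin{remark}
The extra factor $p$ in Part 3 is the source of the exponent $2-r+2H$ below. The mean duration is the only quantity which lacks this factor. It enters $z$ through $\ell$, and by \eqref{phibound} this coordinate is always multiplied by one of order $p$.
\end{remark}

\section{Central limit theorem and statistical applications}\label{secclt}

\paragraph{The estimator}
We observe $(T_i,Y_{T_i})$, with $T_i$ given by \eqref{scheme}, and we put
$$
\tau_i=\eps^{-2}(T_i-T_{i-1}),\qquad\xi_i=\eps^{-1}(Y_{T_i}-Y_{T_{i-1}}).
$$
Let $L=\lceil\log(1/\eps)\rceil$ and $B=L^2$. Divide the indices into the blocks $I_k=\{(k-1)B+1,\dots,kB\}$. For $k>L$, a unit of time is taken from block $k-L$:
$$
s_k=\max\Big(\frac1L,\ \frac1B\sum_{i\in I_{k-L}}\tau_i\Big).
$$
For $1\leq l<L$, block $k-l$ provides an estimate of the exit data:
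$$
\bar\zeta_{k,l}=\frac1B\sum_{i\in I_{k-l}}\zeta(\tau_i,\xi_i;s_k),\qquad\tilde\zeta_{k,l}=\bar\zeta_{k,l}1_{\{\|\bar\zeta_{k,l}\|\leq1/(4R)\}} .
$$
We set $\kappa_i=0$ for $i\leq LB$, and for $i\in I_k$ with $k>L$,
$$
\kappa_i=\sum_{j=1}^L\Phi_j\big(\tilde\zeta_{k,j-1},\dots,\tilde\zeta_{k,1},\zeta(\tau_i,\xi_i;s_k)\big).
$$
The estimator is
$$
\widehat C^\eps_t=\eps^2\sum_{i\geq1:\,T_i\leq t}(1+\kappa_i).
$$
It does not depend on $r$, $H$, $K$ or $F$. Without the corrections $\kappa_i$, it is the counting estimator $\eps^2N_t$ of \cite{rt}.

\begin{theorem}\label{clt}
Let $Y\in\cS(r,H,K)$ with $2H>r-1$. As $\eps\to0$, the processes $\eps^{-1}(\widehat C^\eps-C)$ converge stably in law, for the Skorohod topology, to $(\sqrt{2/3}\,W'_{C_t})_{t\geq0}$, where $W'$ is a standard Brownian motion independent of $\cF$. Moreover $\eps^2N_t\to C_t$ in probability, so that for each $t>0$,
$$
\frac{\widehat C^\eps_t-C_t}{\eps^2\sqrt{2N_t/3}}\longrightarrow\mathcal N(0,1)\quad\text{in law}.
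$$
\end{theorem}

\noindent Since $\widehat C^\eps$ is adapted, the theorem extends to any process which coincides with elements of these classes up to stopping times increasing to infinity.

\begin{example}[L\'evy processes]
A L\'evy process with Gaussian coefficient $A>0$ belongs to $\cS(2,1,K)$ for some $K$. Hence $A$ is estimated at rate $\sqrt{N_t}$, with asymptotic variance $2A^2/3$, whatever the L\'evy measure. This includes measures of Blumenthal-Getoor index $2$.
\end{example}

\begin{example}[Estimation of a time change]
Let $Y$ be obtained by running a L\'evy process with triplet $(A,\nu,\gamma)$, $A>0$, at a speed $\sigma_t$ which is bounded and bounded away from zero, so that $(b_t,c_t,F_t)=\sigma_t(\gamma,A,\nu)$. If $\sigma$ is an It\^o semimartingale with bounded characteristics, then ($\mathbf R$-$\frac12$) holds. Theorem \ref{clt} applies to $A\int_0^t\sigma_u\,du$ for every $\nu$ of index less than $2$, and the speed may depend on the L\'evy process. A rougher speed is allowed if $2H>r-1$. Unlike \cite{rt}, we do need some regularity of the clock, because the estimator uses the durations.
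\end{example}

\begin{example}[Stochastic jump activity]
Let $F_t$ have the density $\lambda^\pm_t|x|^{-1-\alpha_t^\pm}$ for $0<\pm x\leq1$, and vanish elsewhere. Suppose that $\lambda^\pm$, $\alpha^\pm$, $b$ and $c$ are bounded and satisfy the bound in ($\mathbf R$-$\frac12$), that ($\mathbf B$) holds, and that $\alpha^\pm\leq\bar\alpha<2$. The theorem applies, with $F$ a stable measure of index in $(\bar\alpha,2)$. Neither the indices nor the intensities have to be estimated.
\end{example}

\section{Minimax convergence rates}\label{secminimax}

\noindent The next result shows that the rate in Theorem \ref{clt} is optimal and that the threshold $2H=r-1$ cannot be lowered. An estimator is here any measurable function of the observations $(T_i,Y_{T_i})$ with $T_i\leq1$. It may depend on $\eps,r,H,K$.

\begin{theorem}\label{minimax}
Let $r\in[1,2)$, $H\in(0,1]$ and $K\geq2$.
\begin{enumerate}
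\item The estimator of Section \ref{secclt} satisfies
$$
\lim_{x\to\infty}\limsup_{\eps\to0}\sup_{Y\in\cS(r,H,K)}P\Big[\sup_{t\leq1}|\widehat C^\eps_t-C_t|>x\big(\eps+\eps^{2-r+2H}\log^5(1/\eps)\big)\Big]=0 .
$$
\item There is $\delta>0$ such that, the infimum being over all estimators,
$$
\liminf_{\eps\to0}\ \inf_{\widetilde C}\ \sup_{Y\in\cS(r,H,K)}P\big[|\widetilde C-C_1|\geq\delta(\eps\vee\eps^{2-r+2H})\big]\geq\frac13 .
$$
\end{enumerate}
\end{theorem}

\begin{remark}
The lower bound of \cite{jr} is proved with L\'evy processes whose Gaussian coefficient is close to $1$. For $K$ large, it therefore holds on $\cS(r,H,K)$ for every $H$. For $r>1$ and $n$ observations, the error on this class is thus at least of order $(n\log n)^{-(1-r/2)}$ at equidistant times. At hitting times it is $n^{-1/2}\vee n^{-(1-r/2+H)}$, up to a logarithmic factor when $2H\leq r-1$. For $r=3/2$ and $H=1/2$, the exponents are $1/4$ and $1/2$.
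\end{remark}

\begin{remark}
We do not claim that the power of the logarithm or the constant $2/3$ is optimal. The threshold $1/(4R)$ is chosen for the proof and is not tuned for finite samples. Also, as in \cite{rt}, the values $Y_{T_i}$ are observed exactly. The method uses this to tell creeping from small overshoots, and we do not treat noise or rounding.
\end{remark}

\section{Proofs}\label{proofs}

\subsection{Estimates for the Green function}

Put $d(x)=(1-|x|)_+$ and $\|\rho\|_d=\int_Id(x)|\rho|(dx)$. For a Lipschitz function $u$, let
$$
\Delta_yu(x)=u(x+y)-u(x)-y1_{|y|\leq1}u'(x).
$$

\begin{lemma}\label{green.lem}
Let $\rho$ be a finite measure on $I$ and $u=\Gamma\rho$. With universal constants,
$$
\sup|u|+\|u'\|\lesssim\|\rho\|_d,\qquad\|\Delta_yu\|\lesssim(y^2\wedge1)\|\rho\|,\qquad\|\Delta_yu\|_d\lesssim(y^2\wedge1)\|\rho\|_d .
$$
\end{lemma}

\begin{proof}
By linearity and symmetry we may take $\rho=\delta_{1-e}$ with $0<e\leq1$, so that $\|\rho\|_d=e$. Then $0\leq u\leq2e$ and $u$ is unimodal. This gives the first bound, and the other two for $|y|>1$.

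For $|y|\leq1$, Taylor's formula expresses $\Delta_yu$ as the convolution of
$$
u''=-2\delta_{1-e}+(2-e)\delta_1+e\delta_{-1}
$$
with a nonnegative function of integral $y^2/2$ supported in $[-|y|,|y|]$. Hence $\|\Delta_yu\|\leq2y^2$ and $\|\Delta_yu\|_d\lesssim y^2(e+|y|)$. Only the weighted bound for $e<|y|\leq1$ remains. Write $u=u_1+u_2$, with
$$
u_1=2(x-1)_+-2(x-1+e)_+,\qquad u_2=e(x+1)_+-e(x-1)_+ .
$$
The same argument gives $\|\Delta_yu_2\|\leq ey^2$. On $I$, the function $\Delta_yu_1$ vanishes unless $x>1-2|y|$, and $|\Delta_yu_1|\leq2e+2|y|1_{(1-e,1)}$. Thus $\|\Delta_yu_1\|_d\leq8ey^2+2|y|e^2\leq10ey^2$.
\end{proof}

\noindent In the next lemma, $X$ is an It\^o semimartingale starting from $0$, whose spot characteristics $(\beta_t,c_t,\nu_t)$ satisfy
\begin{equation}\label{small}
1/K\leq c_t\leq K,\qquad|\beta_t|\leq p,\qquad\nu_t\leq\nu,\qquad\int(y^2\wedge1)\nu(dy)\leq p,
\end{equation}
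with $\nu$ deterministic. We denote by $\tau$ the exit time from $I$, and set $\cJ_tu=\beta_tu'+\int\Delta_yu\,\nu_t(dy)$.

\begin{lemma}\label{occ.lem}
If $p$ is below a constant depending only on $K$, the following statements hold, also conditionally on the initial $\sigma$-field.
\begin{enumerate}
\item For every stopping time $\sigma$, $E[(\tau-\sigma)_+|\cF_\sigma]\lesssim1$. Consequently $\tau$ has a bounded exponential moment.
\item If $f$ is continuous on $[-1,1]$ and $u=\Gamma f$, then
\begin{align}
E\int_0^\tau c_tf(X_t)dt&=u(0)+E\int_0^\tau\cJ_tu(X_t)dt,\label{D0}\\
E\int_0^\tau t\,c_tf(X_t)dt&=E\int_0^\tau u(X_t)dt+E\int_0^\tau t\,\cJ_tu(X_t)dt.\label{D1}
\end{align}
\item If $f\geq0$ is Borel and $U\geq0$ is adapted, nondecreasing and right-continuous, then
\begin{equation}\label{weighted}
E\int_0^\tau U_tf(X_t)dt\lesssim E[U_\tau]\,\|f\|_d .
\end{equation}
\end{enumerate}
\end{lemma}

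\begin{proof}
Let $\sigma\leq\tau$ be a stopping time and let $f\geq0$ be continuous on $[-1,1]$. Choose $\phi\in C^2_b(\mathbb R)$, convex on $[-2,2]$, with $\phi''=2f$ on $I$ and $|\phi|+|\phi'|\lesssim\|f\|$. Since $\Delta_y\phi\geq0$ on $I$ for $|y|\leq1$, It\^o's formula gives, for every integer $j$,
$$
E\int_{\sigma\wedge j}^{\tau\wedge j}f(X_t)dt\lesssim\|f\|\big(P[\sigma<\tau]+pE[\tau\wedge j-\sigma\wedge j]\big).
$$
Taking $f=1$ and $p$ small, we get $E[\tau-\sigma]\lesssim P[\sigma<\tau]$, and then
\begin{equation}\label{crude}
E\int_\sigma^\tau f(X_t)dt\lesssim P[\sigma<\tau]\,\|f\|.
\end{equation}
Replacing $\sigma$ by $\tau$ outside an event of $\cF_\sigma$ turns such bounds into conditional ones. Part 1 follows, the tail of $\tau$ being geometric by Markov's inequality.

For Part 2, let $\bar u\in C_b^2(\mathbb R)$ agree with $u$ on $[-1,1]$. Apply It\^o's formula to $\bar u(X_t)$ and $t\bar u(X_t)$. The bounded function $u-\bar u$ vanishes on $[-1,1]$, so it is nonzero at $X_\tau$ only if the exit is by a jump. Its contribution is therefore given by the compensation formula. Since $u(X_\tau)=0$ and $u''=-2f$ on $I$, we obtain \eqref{D0} and \eqref{D1}. We also obtain \eqref{D0} with the integrals starting at $\sigma$ and with $E[u(X_\sigma)]$ in place of $u(0)$.

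For $\delta\in(0,1]$, let $M_\delta$ be the smallest constant such that
$$
E\int_\sigma^\tau f(X_t)dt\leq M_\delta P[\sigma<\tau]\,(\|f\|_d+\delta\|f\|)
$$
for all $\sigma\leq\tau$ and all continuous $f\geq0$. It is finite by \eqref{crude}, and the inequality extends to Borel $f\geq0$. We have $|\cJ_tu|\leq p|u'|+\int|\Delta_yu|\nu(dy)$. Hence \eqref{D0}, started at $\sigma$, and Lemma \ref{green.lem} give $M_\delta\lesssim1+pM_\delta$. So $M_\delta\lesssim1$ for small $p$, and we may let $\delta\to0$. To get \eqref{weighted}, apply the resulting bound to $\sigma=\tau\wedge\inf\{t:U_t>x\}$ and integrate over $x>0$.
\end{proof}

\subsection{Proof of Proposition \ref{inv.prop}}

\paragraph{Part 1}
The maps $\Gamma$, $\cB$, $\Lambda$ and convolution are obtained by integrating bounded measurable signed kernels against their arguments. This property is preserved by composition, so it holds for $Z_j$ and $\Phi_j$. Put $\bar q=\max(1,\|\mathcal Q\|)$. The number of terms generated by \eqref{recursion} is a Catalan number, at most $4^{j-1}$. Therefore
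\begin{equation}\label{catalan}
\|Z_j\|\leq(4\bar q)^{j-1}\|\mathcal L\|^j=R^j/(4\bar q).
\end{equation}

The vector $\mathcal Q(Z,Z')$ does not involve $\ell'$, and $\ell$ affects only the $\ell$-coordinate of $\mathcal Lz$. By induction, $\Phi_j$ does not depend on the $\ell$-coordinate of $z_j$. This proves \eqref{phibound}. Finally, for $f(x)=1-x^2$, we have $(G_0*\tilde f)(0)=(G_0*\tilde f)(1)=5/6$. So $\alpha$ does not appear in $\Phi_1$, which has the form given in Remark \ref{first.rem}.

\paragraph{Part 2}
After a linear change of time, with the same change for $s$, we may assume that $A=1$. Write $\cJ$ for $\cJ_t$, and let $\cJ^*u=-\gamma u'+\int\Delta_{-y}u\,\nu(dy)$ be its adjoint. Constants are universal in this part.\\

\noindent\textit{Step 1.}\quad We identify the occupation densities. By Lemma \ref{green.lem}, the operator $\mathcal T\rho=1_I\cJ^*\Gamma\rho$ maps finite measures on $I$ to $L^1(I)$ with norm $O(p_0)$. For small $p_0$, define
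$$
w=\sum_{j\geq1}\mathcal T^j\delta_0,\quad G=\Gamma(\delta_0+w),\qquad v=\sum_{j\geq1}\mathcal T^jG,\quad G_1=\Gamma(G+v).
$$
Then $\|w\|+\|v\|\lesssim p_0$, and on $I$ we have $\cJ^*G=w$ and $\cJ^*G_1=v$. For $u=\Gamma f$, the symmetry of $g$ and duality give
$$
G(f)=u(0)+G(\cJ u),\qquad G_1(f)=G(u)+G_1(\cJ u).
$$
By \eqref{D0} and \eqref{D1}, the measures $f\mapsto E\int_0^\tau t^qf(X_t)dt$, $q=0,1$, satisfy the same equations. By \eqref{weighted}, they have bounded densities. Since $\|\cJ u\|\lesssim p_0\|f\|$, the equations have only one bounded solution. These measures are therefore $G$ and $G_1$. In particular,
\begin{equation}\label{meantime}
E[\tau]=\int G=1+\langle w\rangle .
\end{equation}

\noindent\textit{Step 2.}\quad Dynkin's formula for $\phi(X_t)$ and $t\phi(X_t)$, with $\phi\in C_c^2(\mathbb R)$, gives the identities between measures
$$
P[X_\tau\in\cdot\,]=\delta_0+\tfrac12G''+\cJ^*G,\qquad E[\tau;X_\tau\in\cdot\,]=G+\tfrac12G_1''+\cJ^*G_1 .
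$$
Put $\check n=sn$. Restricting to $O$ and using Step 1 on $I$, we get
$$
\cJ^*G=m+w,\qquad\cJ^*G_1=\check n+v .
$$
In particular $\|\check n\|\lesssim p_0$, by Lemma \ref{green.lem}. The atoms at $\pm1$ give $P[X_\tau=\pm1]=\frac12+\int\frac{1\pm x}2\,w(dx)$, that is,
\begin{equation}\label{moments}
\int w(dx)=-m(O),\qquad\int x\,w(dx)=\alpha .
\end{equation}
Moreover $(1-\ell)\check n=E[\tau]\,n$. By \eqref{meantime}, this is the first equation of \eqref{system}.\\

\noindent\textit{Step 3.}\quad We eliminate $\gamma$ and $\nu$. The operator $\cJ^*$ acts by Fourier multiplication, so $G''*\cJ^*G_1=G_1''*\cJ^*G$. This reads
$$
(D+\cB w)*(\check n+v)=\big(V+\cB(\Gamma w+v)\big)*(m+w).
$$
Hence the first argument of $\Lambda$ in \eqref{system} is equal to
$$
\rho:=V*w-D*v=w+D*(w-v)-G_0*w .
$$
By construction, $D*\tilde f=0$ and $D*f^\flat=f/2$ on $I\setminus\{0\}$. As $D$ and $G_0$ are symmetric, it follows that
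$$
\rho(\tilde f)=w(f)-w(G_0*\tilde f),\qquad\rho(f^\flat)=\tfrac12(w-v)(f)-(G_0*w)(f^\flat).
$$
The function $G_0*\tilde f$ is $C^1$, and its second derivative $2D*\tilde f$ vanishes a.e.\ on $I$. It is therefore affine on $[-1,1]$, so its integral against $w$ is determined by \eqref{moments}. Comparing with \eqref{Lambda}, we obtain $(w,v)=\Lambda(\rho,-m(O),\alpha)$. This is the second equation of \eqref{system}.\\

\noindent\textit{Step 4.}\quad We have shown that $Z=(z,w,v,\check n)$ solves $Z=\mathcal Lz+\mathcal Q(Z,Z)$, with $\|Z\|\leq1/(16\bar q)+O(p_0)$. By \eqref{catalan}, the series $Z^*=\sum_jZ_j(z,\dots,z)$ converges and $\|Z^*\|\leq1/(12\bar q)$. By \eqref{recursion}, it solves the same equation. Thus
$$
\|Z-Z^*\|\leq\bar q\,(\|Z\|+\|Z^*\|)\,\|Z-Z^*\|,
$$
which forces $Z=Z^*$ if $p_0$ is small. Now \eqref{formula} follows from \eqref{meantime}.

\subsection{Proof of Proposition \ref{freeze.prop}}

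The rescaled process and the frozen process satisfy \eqref{small} with $\nu(dy)=\eps^2F(\eps\,dy)$. In this proof, the characteristics are indexed by the rescaled time, those of the frozen process carry the sign $\circ$, and $E$ stands for $E_T$. We use regular versions of the conditional laws and occupation measures. Estimates between them need only be checked on countably many test functions, so that $\cF_T$-measurable quantities can be treated as constants.\\

\noindent\textit{Step 1.}\quad The exponential moment is given by Lemma \ref{occ.lem}. Let $U$ be one of $b$, $c$, $a(x)$, and put $O_j=\sup_{j\leq t\leq j+1}|U_t-U_j|$. Then $\sup_{t\leq\tau}|U_t-U_0|\leq\sum_{j\geq0}1_{\tau>j}O_j$. Use $1+\tau\leq j+2+(\tau-j-1)_+$, and condition first at time $j+1$ and then at time $j$. Lemma \ref{occ.lem} and ($\mathbf R$-$H$) give
\begin{equation}\label{osc}
E\Big[(1+\tau)\sup_{t\leq\tau}|U_t-U_0|\Big]\lesssim\eta\sum_{j\geq0}(j+1)P[\tau>j]\lesssim\eta .
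\end{equation}
Integrating in $x$ completes the proof of Part 1.

We now apply \eqref{weighted} with the weight $(1+t)\sup_{t'\leq t}|U_{t'}-U^\circ|$, separately for each $x$ when $U=a(x)$. By \eqref{osc} and Fubini's theorem, if $\|f\|_d\lesssim1$ and $\|f_y\|_d\lesssim y^2\wedge1$, then
\begin{gather}
E\int_0^\tau(1+t)|c_t-c^\circ||f(X_t)|dt\lesssim\Theta,\label{errc}\\
E\int_0^\tau(1+t)\Big\{|\beta_t-\beta^\circ||f(X_t)|+\int|f_y(X_t)|\,|\nu_t-\nu^\circ|(dy)\Big\}dt\lesssim p\Theta.\label{errj}
\end{gather}

\noindent\textit{Step 2.}\quad Put $\mu_q(f)=E\int_0^\tau t^qf(X_t)dt$, and define $\mu_q^\circ$ in the same way. By \eqref{weighted}, these measures have densities $O(d)$. Hence
$$
e_q=\sup\{|\mu_q(f)-\mu_q^\circ(f)|:\|f\|_d\leq1\}
$$
is finite, and the supremum may be restricted to continuous $f$. For such $f$ and $u=\Gamma f$, equations \eqref{D0}, \eqref{D1}, \eqref{errc}, \eqref{errj} and Lemma \ref{green.lem} give
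$$
c^\circ\mu_0(f)=u(0)+\mu_0(\cJ^\circ u)+O(\Theta),\qquad c^\circ\mu_1(f)=\mu_0(u)+\mu_1(\cJ^\circ u)+O(\Theta).
$$
The measures $\mu_q^\circ$ satisfy these equations without remainder. Since $\|u\|_d\lesssim1$ and $\|\cJ^\circ u\|_d\lesssim p$, we get $e_0\lesssim pe_0+\Theta$ and $e_1\lesssim e_0+pe_1+\Theta$. For small $p$, it follows that $e_0+e_1\lesssim\Theta$. The choice $f=1$ gives the estimate for $E[\tau]$.\\

\noindent\textit{Step 3.}\quad Consider a quantity of the form
$$
E\int_0^\tau t^q\Big\{\beta_tf(X_t)+\int f_y(X_t)\nu_t(dy)\Big\}dt,\qquad\|f\|_d\lesssim1,\quad\|f_y\|_d\lesssim y^2\wedge1 .
$$
It is $O(p)$ by \eqref{weighted}. It differs from its frozen counterpart by $O(p\Theta)$, by \eqref{errj} and Step 2. All remaining assertions are of this type.
\begin{itemize}
\item If $|\phi|\leq1_O$, the compensation formula puts $E[\tau^q\phi(\xi)]$ in this form, with $f=0$ and $f_y=\phi(\cdot+y)$. Indeed $\|1_O(\cdot+y)\|_d\lesssim y^2\wedge1$, and this makes the bounds uniform in $\phi$.
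\item Fix $\chi\in C_b^2(\mathbb R)$ with $\chi(x)=x$ on $[-2,2]$. Then $E[\chi(\xi)]$ has this form, with $f=\chi'$ and $f_y=\Delta_y\chi$. Subtracting $E[\chi(\xi)1_O(\xi)]$ leaves $E[\xi1_{|\xi|=1}]$.
\item By Lemma \ref{green.lem}, the last term of \eqref{D0} has this form when the test function is bounded by $1$, and the term $u(0)$ is the integral of the test function against $G_0$. The test function $1$ gives the assertions on $\theta$.
\end{itemize}

\subsection{Proof of Theorem \ref{clt}}

Fix a horizon $t_0$ and put $N^*=\lceil2Kt_0\eps^{-2}\rceil$. Constants may now depend on $t_0$ and $H$ as well. Let $\cG_i=\cF_{T_i}$ and $\theta_i=\eps^{-2}(C_{T_i}-C_{T_{i-1}})$. Denote by $\bar\theta_i$ and $\bar\kappa_i$ the conditional expectations of $\theta_i$ and $\kappa_i$ given $\cG_{i-1}$. Then
\begin{equation}\label{decomp}
\eps^{-1}(\widehat C_t^\eps-C_{T_{N_t}})=\eps\sum_{i\leq N_t}(\bar\theta_i-\theta_i)+\eps\sum_{i\leq N_t}(\kappa_i-\bar\kappa_i)+\eps\sum_{i\leq N_t}(1+\bar\kappa_i-\bar\theta_i).
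\end{equation}
The condition $2H>r-1$ will only be used in the last step.\\

\noindent\textit{Step 1.}\quad Let $X^\eps_t=\eps^{-1}(Y_t-Y_{T_{N_t}})$, and let $f$ be continuous on $[-1,1]$. By Part 2 of Proposition \ref{freeze.prop} and Doob's inequality,
$$
E\max_{j\leq N^*}\Big|\int_0^{T_j}f(X_t^\eps)dC_t-\eps^2jG_0(f)\Big|\lesssim(p+\eps)\|f\|_\infty .
$$
Take $f=1$ and recall that $C_{t_0}\leq Kt_0$. We see that $N_{t_0}<N^*$ with probability tending to one, so that only the indices $i\leq N^*$ matter. The exponential moments give $\eps\max_{i\leq N^*}\theta_i\to0$ in probability. Hence $C_{T_{N_t}}$ may be replaced by $C_t$ in \eqref{decomp}, and uniformly in $t\leq t_0$, in probability,
\begin{equation}\label{lln}
\eps^2N_t\to C_t,\qquad\int_0^tf(X_u^\eps)dC_u\to G_0(f)\,C_t .
\end{equation}

\noindent\textit{Step 2.}\quad We treat the first sum in \eqref{decomp}. Let $Y^c$ be the continuous martingale part of $Y$, and $M^\eps_t=2\int_0^tX^\eps_{u-}dY^c_u$. Choose $\phi\in C_b^2(\mathbb R)$ with $\phi(x)=x^2$ on $[-2,2]$. It\^o's formula on $[T_{i-1},T_i]$ gives
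$$
\theta_i=1-\eps^{-1}(M^\eps_{T_i}-M^\eps_{T_{i-1}})+r_i .
$$
Here $r_i$ is the sum of $\phi(\xi_i)-1$, of a drift term $O(p\tau_i)$, and of a compensated sum of jumps with predictable bracket $O(p\tau_i)$. The first of these is bounded and vanishes unless $\xi_i\in O$. Thus $E[r_i^2]\lesssim p$. By Doob's inequality, the first sum equals $M^\eps_{T_{N_t}}+o_P(1)$ uniformly in $t\leq t_0$. The oscillation of $M^\eps$ on $[T_{i-1},T_i]$ has a fourth moment $O(\eps^4)$, so $M^\eps_{T_{N_t}}$ may be replaced by $M^\eps_t$.

Since $G_0(x^2)=1/6$ and $G_0(x)=0$, \eqref{lln} gives
$$
\langle M^\eps,M^\eps\rangle_t\to\tfrac23C_t,\qquad\langle M^\eps,Y^c\rangle_t\to0
$$
in probability. Moreover, $M^\eps$ is continuous, and it is orthogonal to every bounded martingale orthogonal to $Y^c$. Under these conditions, Theorem IX.7.3 of \cite{js} states that $M^\eps$ converges stably to a process which, given $\cF$, is a continuous centered Gaussian martingale with variance $\frac23C_t$.\\

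\noindent\textit{Step 3.}\quad We show that the estimated exit data are small. For $k>L$, freeze the characteristics at $S_k=T_{(k-L)B}$, the end of the block which defines $s_k$. With the frozen process, put
$$
z_k=E^\circ[\zeta(\tau^\circ,\xi^\circ;s_k)],\qquad A_k=\{\|z_k\|\leq1/(4R)\}.
$$
Both are $\cF_{S_k}$-measurable. For $(k-L)B<i\leq kB$, put
$$
\zeta_{k,i}=\zeta(\tau_i,\xi_i;s_k),\qquad z_{k,i}=E[\zeta_{k,i}|\cG_{i-1}],\qquad\Theta_{k,i}=\Theta(S_k,T_{i-1}).
$$
By the triangle inequality and Part 1 of Proposition \ref{freeze.prop}, $E[\Theta_{k,i}]\lesssim L^3\eta$. On $A_k$ we have $1/s_k\lesssim1$, because $E^\circ[\tau^\circ]=1/c_{S_k}+O(p)$. Proposition \ref{freeze.prop} therefore gives, on $A_k$,
\begin{equation}\label{onA}
\|z_k\|_*\lesssim p,\qquad\|z_{k,i}-z_k\|_*\lesssim p\,\Theta_{k,i},\qquad\|z_{k,i}-z_k\|\lesssim\Theta_{k,i}.
\end{equation}

We claim that for every $\delta>0$ there is $K_\delta$ such that, for $\eps$ small enough and all $k>L$, $1\leq l<L$,
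\begin{equation}\label{conc}
P[\|z_k\|>\delta]+P[\|\bar\zeta_{k,l}\|>\delta]\leq K_\delta L^3\eta .
\end{equation}
Consider the four variables $1_O(\xi_i)$, $\tau_i1_O(\xi_i)$, $\xi_i1_{|\xi_i|=1}$ and $\tau_i$. They have bounded conditional exponential moments. The conditional means of the first three are $O(p)$, and that of the last is $1/c_{T_{i-1}}+O(p+\eta)$. Fix $\delta'>0$ and one of the blocks $k-L,\dots,k-1$. By Bernstein's inequality for martingales, the block averages of these variables are within $\delta'$ of the averaged conditional means, outside an event of probability $O(e^{-B/K_{\delta'}})=o(\eta)$. Also, $E|c_{T_{i-1}}-c_{S_k}|\lesssim L^3\eta$ in these blocks.

Hence, outside an event of probability at most $K_{\delta'}L^3\eta$ (with a larger $K_{\delta'}$), the first three averages are smaller than $3\delta'$ in absolute value, and the last is within $3\delta'$ of $1/c_{S_k}$. Apply this to the blocks $k-L$ and $k-l$. If $\delta'$ is small, then $s_k$, $E^\circ[\tau^\circ]$ and the mean duration in block $k-l$ are all close to $1/c_{S_k}\geq1/K$, and \eqref{conc} follows.\\

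\noindent\textit{Step 4.}\quad We treat the second sum in \eqref{decomp}. Let $i\in I_k$. By Part 1 of Proposition \ref{inv.prop}, and since every term of order $j\geq2$ contains $\tilde\zeta_{k,1}$,
$$
|\kappa_i|\lesssim(1+\tau_i/s_k)\big(1_O(\xi_i)+\|\tilde\zeta_{k,1}\|\big).
$$
We have $1/s_k\lesssim1$ on $A_k$, and $1/s_k\leq L$ everywhere. Therefore
$$
E[\kappa_i^2]\lesssim p^{1/2}+E\|\tilde\zeta_{k,1}\|^2+L^2P[A_k^c].
$$
By \eqref{conc}, this tends to zero uniformly in $i$. By Doob's inequality, the second sum tends to zero uniformly in probability.\\

\noindent\textit{Step 5.}\quad We turn to the third sum in \eqref{decomp}, which is the bias. The indices $i\leq LB$ contribute $O(\eps L^3p)$. Let $i\in I_k$ with $k>L$. The forms $\Phi_j$ are given by bounded kernels, so they commute with conditional expectations, and
$$
\bar\kappa_i=\sum_{j=1}^L\Phi_j(\tilde\zeta_{k,j-1},\dots,\tilde\zeta_{k,1},z_{k,i}).
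$$
Outside $A_k$, \eqref{phibound} and Part 2 of Proposition \ref{freeze.prop} give $|1+\bar\kappa_i-\bar\theta_i|\lesssim pL$.

On $A_k$, we can replace $z_{k,i}$ by $z_k$ at the cost $O(p\Theta_{k,i})$, by \eqref{phibound} and \eqref{onA}. We can replace $\bar\theta_i$ by $c_{S_k}E^\circ[\tau^\circ]$ at the same cost. For small $\eps$, Proposition \ref{inv.prop} applies to the frozen process and gives
$$
c_{S_k}E^\circ[\tau^\circ]=1+\sum_{j=1}^L\Phi_j(z_k,\dots,z_k)+O(p4^{-L}).
$$
We telescope the difference between the two series, one argument at a time. This yields
\begin{equation}\label{bias}
1+\bar\kappa_i-\bar\theta_i=\sum_{l=1}^{L-1}\Psi_{k,l}(\tilde\zeta_{k,l}-z_k)+O\big(p\,\Theta_{k,i}+p4^{-L}+pL1_{A_k^c}\big),
\end{equation}
where
$$
\Psi_{k,l}(z)=1_{A_k}\sum_{j=l+1}^L\Phi_j(\tilde\zeta_{k,j-1},\dots,\tilde\zeta_{k,l+1},z,\underbrace{z_k,\dots,z_k}_{l}).
$$
The linear form $\Psi_{k,l}$ is known at the beginning of block $k-l$. Its last argument is $z_k$, so its norm is $O(p4^{-l})$ by \eqref{phibound} and \eqref{onA}.

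Since $4^{-L}=o(\eps)$, the remainders in \eqref{bias}, summed over $i\leq N^*$ and multiplied by $\eps$, have expectation $O(p+\eps^{-1}p\eta L^4)$. The main term in \eqref{bias} is $O(p)$ and does not depend on $i\in I_k$. An incomplete last block thus contributes $O(\eps Bp)$. For the complete blocks, write
$$
\tilde\zeta_{k,l}-z_k=\frac1B\sum_{i\in I_{k-l}}(\zeta_{k,i}-z_{k,i})+\frac1B\sum_{i\in I_{k-l}}(z_{k,i}-z_k)+(\tilde\zeta_{k,l}-\bar\zeta_{k,l}),
$$
and consider the contribution of each term to $\eps B\sum_k\Psi_{k,l}(\tilde\zeta_{k,l}-z_k)$.
\begin{itemize}
\item For fixed $l$, each index $i$ belongs to only one block $I_{k-l}$. The variables $\Psi_{k,l}(\zeta_{k,i}-z_{k,i})$ are martingale differences for $(\cG_i)$, with variance $O(p^216^{-l})$. By Doob's inequality, the maximum of the partial sums of the first contribution is $O(p4^{-l})$ in $L^2$.
\item On $A_k$, the norm of the second term has expectation $O(L^3\eta)$, by \eqref{onA}.
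\item On $A_k$, the variable $\|\bar\zeta_{k,l}\|$ has a bounded exponential moment. The norm of the third term therefore has expectation at most
$$
L^2P\big[\|\bar\zeta_{k,l}\|>1/(4R)\big]+E\big[1_{A_k}\|\bar\zeta_{k,l}\|1_{\{\|\bar\zeta_{k,l}\|>L^2\}}\big]\lesssim L^5\eta .
$$
\end{itemize}
The last two contributions are thus $O(\eps^{-1}p\eta L^54^{-l})$ in $L^1$. Summing over $l$, we obtain
\begin{equation}\label{biasfinal}
E\max_{j\leq N^*}\Big|\eps\sum_{i\leq j}(1+\bar\kappa_i-\bar\theta_i)\Big|\lesssim p+\eps^{-1}p\eta L^5\lesssim p+\eps^{2H+1-r}L^5 .
\end{equation}
This tends to zero when $2H>r-1$, which proves the stable convergence. The last assertion follows from \eqref{lln}.

\subsection{Proof of Theorem \ref{minimax}}

\paragraph{Part 1}
For $r<2$, the bound $p\leq3K\eps^{2-r}$ makes all estimates of the preceding proof uniform over $\cS(r,H,K)$. The first two sums in \eqref{decomp} have maxima bounded in $L^2$, and the third is controlled by \eqref{biasfinal}. Together with Step 1, this gives the result.

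\paragraph{Part 2, the bound $\eps$}
Compare Brownian motions with variances $1$ and $1+2\delta\eps$. In both cases the $\xi_i$ are independent symmetric signs, independent of the durations. The durations are i.i.d.\ from the scale family generated by the density $f$ of the exit time of a standard Brownian motion from $I$. The two classical series for $f$, for small and for large times, show that $|tf'(t)/f(t)|\lesssim t+1/t$. So this family has finite Fisher information. The squared Hellinger distance between the laws of the first $\lceil3\eps^{-2}\rceil$ observations is therefore $O(\delta^2)$. These observations cover $[0,1]$ with probability tending to one. For small $\delta$, the two-point testing bound gives the claim.

\paragraph{Part 2, the bound $\eps^{2-r+2H}$}
Only the case $2H<r-1$ remains, so that $H<1/2$. We construct two models whose observations have exactly the same law. Put $\lambda=\eps^{2-r}$ and $k(x)=(\frac14-|x|)_+$, and let
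$$
\mathcal Ku(x)=\tfrac12u(x+\tfrac14)+\tfrac12u(x-\tfrac14)-u(x)=\tfrac12(k*u)''(x).
$$

\noindent\textit{Step 1.}\quad Let $X^0$ be the L\'evy process with generator $\mathcal A^0=\frac12\partial_x^2+\lambda\mathcal K$. Let $\varrho_t(x)$ be its density when it is killed on leaving $I$. If $P_t$ and $\varrho^B_t$ denote the semigroup and the density of killed Brownian motion, then
$$
e^{-\lambda t}\varrho^B_t\leq\varrho_t\leq t^{-1/2},\qquad\varrho_t=\varrho_t^B+\lambda\int_0^tP_{t-t'}\mathcal K\varrho_{t'}\,dt' .
$$
The method of images gives $\|\partial_xP_tf\|_\infty\lesssim t^{-1/2}\|f\|_\infty$ and $\|\partial_tP_tf\|_\infty\lesssim t^{-1}\|f\|_\infty$. Hence on $[1,2]\times[-\frac34,\frac34]$ the function $\varrho$ is bounded below, Lipschitz in $x$ and $\frac12$-H\"older in $t$, uniformly in $\lambda\leq1$.

Fix a smooth nonzero function $\psi(t,x)\geq0$, supported in $[1,2]\times[-\frac14,\frac14]$, with small $C^1$ norm. Put $\Psi=k*(\psi\varrho)/\varrho$, the convolution being in $x$. This function is nonnegative and supported in $[1,2]\times[-\frac12,\frac12]$. It is Lipschitz in $x$ and $\frac12$-H\"older in $t$, with constants $O(\|\psi\|_{C^1})$. Let $X^1$ be the jump diffusion starting from $0$ with generator
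$$
\mathcal A^1=\tfrac12(1-\lambda\eta\Psi)\partial_x^2+\lambda(1+\eta\psi)\mathcal K .
$$
It is well defined and Markov, since its diffusion coefficient is Lipschitz and its jump rate is bounded. Integration by parts shows that, for every $t$ and every $u$ which is $C^2$ on $I$,
\begin{equation}\label{match}
\int\varrho_t\,(\mathcal A^1-\mathcal A^0)u\,dx=\lambda\eta\int\Big\{\psi\varrho_t\,\mathcal Ku-\tfrac12\big(k*(\psi\varrho_t)\big)u''\Big\}dx=0 .
\end{equation}

\noindent\textit{Step 2.}\quad We show that $(\tau,X_\tau)$ has the same law for $X^0$ and $X^1$. Let $f$ be smooth with compact support in $(0,3)\times I$. Consider the problem
$$
\partial_tu+\mathcal A^1u=-f\ \text{ on }(0,3)\times I,\qquad u=0\ \text{ if }|x|\geq1\text{ or }t=3 .
$$
Without the term in $\mathcal K$, Schauder's theorem \cite[Theorem IV.5.2]{lsu} provides a bounded solution operator, from sources in the parabolic H\"older space $C^{1/4,1/2}$ which vanish at $t=3$ into $C^{5/4,5/2}([0,3]\times[-1,1])$. On solutions extended by zero, the term in $\mathcal K$ maps back into this space of sources with norm $O(\lambda)$. For small $\eps$, a contraction argument thus gives a classical solution $u$.

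Apply It\^o's formula to $u$ under both laws, and use \eqref{match}. We get
$$
E^1\int_0^\tau f(t,X_t)dt=u(0,0)=E^0\int_0^\tau f(t,X_t)dt .
$$
So $X^1$ also has the killed density $\varrho_t$ for a.e.\ $t<3$. The two dynamics coincide after time $2$, so this holds for a.e.\ $t>0$. For $\phi\in C_c^\infty([0,\infty)\times\mathbb R)$ and $j=0,1$, it follows that
$$
E^j[\phi(\tau,X_\tau)]=\phi(0,0)+\int_0^\infty\!\!\int\varrho_t\,(\partial_t+\mathcal A^j)\phi\,dx\,dt .
$$
By \eqref{match}, the right-hand side does not depend on $j$.\\

\noindent\textit{Step 3.}\quad Let $Y^j$ be obtained by concatenating independent copies of $X^j$ stopped at $\tau$, with space multiplied by $\eps$ and time by $\eps^2$. By Step 2, the observations of $Y^0$ and $Y^1$ have the same law. With $\pi_t=(\eps^{-2}(t-T_{N_t}),X^\eps_t)$, the characteristics of $Y^j$ are given by
$$
b=0,\quad c_t=1-j\lambda\eta\Psi(\pi_t),\quad a_t=\tfrac12\big(1+j\eta\psi(\pi_t)\big),\quad F=\eps^{-r}(\delta_{\eps/4}+\delta_{-\eps/4}).
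$$
Conditions ($\mathbf B$) and ($\mathbf J$-$r$) clearly hold.

We check ($\mathbf R$-$H$). If $h\geq\eps^2$, the oscillations of $c$ and $a$ are $O(\|\psi\|_{C^1}\eta)$, and $\eta\leq h^H$. If $h<\eps^2$, their oscillations on $[T,T+h]$ are at most of order
$$
\|\psi\|_{C^1}\,\eta\,\eps^{-1}\Big(h^{1/2}+\sup_{u\leq h}|Y_{T+u}-Y_T|\Big).
$$
This remains true if the interval contains sampling times, because $\psi$ and $\Psi$ vanish at the exit position and during a time $\eps^2$ after each sampling time. The conditional expectation of this bound is $O(\|\psi\|_{C^1}\eta(h/\eps^2)^{1/2})$, and $\eta(h/\eps^2)^{1/2}\leq h^H$ since $H<1/2$. So both processes belong to $\cS(r,H,K)$ if $\psi$ is small enough.\\

\noindent\textit{Step 4.}\quad For $Y^0$ we have $C_1=1$. For $Y^1$, the difference $1-C_1$ is at least $\lambda\eta\eps^2$ times the sum of the first $N_1$ independent copies of $\int_0^\tau\Psi(t,X^1_t)dt$. These variables are nonnegative and bounded. Their mean is
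$$
\iint k*(\psi\varrho)\,dx\,dt=\frac1{16}\iint\psi\varrho\,dx\,dt,
$$
which is bounded below uniformly in $\eps$. Moreover $\eps^2N_1\to1$ in probability, by Step 1 of the proof of Theorem \ref{clt}. By Chebyshev's inequality, there is $\delta>0$ such that $1-C_1\geq2\delta\lambda\eta$ with probability tending to one.

For any estimator $\widetilde C$, the event $\{|\widetilde C-1|<\delta\lambda\eta\}$ has the same probability in both models. If this probability is at most $1/2$, the error for $Y^0$ is at least $\delta\lambda\eta$ with probability at least $1/2$. Otherwise the same is true for $Y^1$, with probability at least $1/2-o(1)$. Since $\lambda\eta=\eps^{2-r+2H}$, the theorem is proved.

\end{document}
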